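\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amsfonts,latexsym,url}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=magenta,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PSres}{\operatorname{PSres}}
\newcommand{\Sres}{\operatorname{Sres}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\coeff}{\operatorname{coeff}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}

\newenvironment{proof}[1][Proof]{%
  \trivlist \item[\hskip \labelsep{\it #1.}]}{\hfill\mbox{$\Box$}\endtrivlist}

\begin{document}

\begin{frontmatter}

\title{Subresultants have formulae of polynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

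\begin{abstract}
We prove that, over any infinite field, the subresultants of two arbitrary
univariate polynomials are given by division-free arithmetic formulae of
polynomial size and logarithmic depth. The result comes from an explicit
identity, valid for all root multiplicities, which expresses a Toeplitz
determinant through constant terms of products of $2\times2$ matrices. It
extends to all matrices of bounded displacement rank. It follows that integer
subresultants can be computed in logarithmic space, and that in characteristic
different from two subresultants are complete for formulae of polynomial size.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Consider two polynomials $f=f_mx^m+\cdots+f_0$ and $g=g_nx^n+\cdots+g_0$ of
degrees $m$ and $n$ over a field $\K$, and an integer $0\le d<\min\{m,n\}$. To
each of the $m+n-2d$ polynomials
\begin{equation}\label{rows}
x^{n-d-1}f,\ \dots,\ xf,\ f,\quad x^{m-d-1}g,\ \dots,\ xg,\ g
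\end{equation}
attach the row made of its coefficients of $x^{m+n-d-1},\dots,x^{d+1}$,
followed by the polynomial itself. The determinant of these rows is the
\emph{order-$d$ subresultant} $\Sres_d(f,g)$. It has degree at most $d$, and
its coefficient of $x^d$ is the \emph{principal subresultant} $\PSres_d(f,g)$.
Expansion along the last column gives the B\'ezout identity
\[
\Sres_d(f,g)=F_d\,f+G_d\,g,\qquad \deg F_d<n-d,\quad \deg G_d<m-d .
\]

Suppose that $f$ and $g$ are monic, with multisets of roots $A$ and $B$, and
write $\cR(Y,Y')=\prod_{y\in Y,\,y'\in Y'}(y-y')$. For $d=0$ the determinant
is evaluated by Poisson's formula $\Res(f,g)=\cR(A,B)$. This formula has two
virtues: it holds whatever the multiplicities are, and it is short. Its
classical extension to $d>0$, Sylvester's sum~\cite{Syl53}
\[
\Sres_d(f,g)=(-1)^{d(m-d)}\sum_{A'\subset A,\ |A'|=d}
\frac{\cR(A\setminus A',B)\,\cR(x,A')}{\cR(A',A\setminus A')},
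\]
has neither. It requires $f$ to be square-free, and it has $\binom md$ terms.

The first virtue has been recovered gradually. The order $d=1$ was treated
in~\cite{DKS13}. Bostan, D'Andrea, Krick, Szanto and Valdettaro~\cite{BDKSV17}
found a hypergeometric expression for all $d$ when $f=(x-\alpha)^m$ and
$g=(x-\beta)^n$, which was identified with a Jacobi polynomial
in~\cite{BKSV20}. Arbitrary multiplicities were reached in~\cite{DKSV19}, see
also~\cite{RS20}. The expressions obtained there are again sums over subsets,
with exponentially many terms in general.

To discuss the second virtue we use the standard measure of length. A
\emph{circuit} over $\K$ starts from variables and elements of $\K$ and applies
binary additions and multiplications, with no divisions. Its \emph{size} is the
number of nodes, and its \emph{depth} is the length of the longest path. A
\emph{formula} is a circuit in which no value is used twice. A circuit of depth
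$\delta$ unfolds into a formula of size less than $2^{\delta+1}$, and a formula
of size $S$ can be rebalanced to depth $O(\log S)$~\cite{Bre74}.

For $m\le n$, subresultants have circuits of polynomial size and depth
$O(\log^2n)$, as all determinants do~\cite{BGH82,Ber84,Gat84}. This gives
formulae of size $n^{O(\log n)}$, and we know of no better published bound for
general $d$. Andrews and Wigderson~\cite{AW24} showed that the resultant and
the gcd can be computed in polynomial size and constant depth, if gates of
unbounded fan-in (and zero tests, for the gcd) are allowed. They asked about
the whole extended Euclidean scheme. Ferman~\cite{Fer26} proved that in
characteristic zero constant depth is impossible for this scheme, and already
for the principal subresultants; he reports that Andrews and Wigderson obtained
his main result independently. These works leave open whether subresultants have short
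formulae, are as hard as general determinants, or lie in between.

\medskip
Our main result is that they have short formulae. Here and below, all implied
constants are absolute unless stated otherwise.

\begin{theorem}\label{main}
There is a constant $c$ such that the following holds if $\K$ is infinite or
has at least $(m+n)^c$ elements. For $0\le d<\min\{m,n\}$, each coefficient of
$\Sres_d(f,g)$, $F_d$ and $G_d$, regarded as a polynomial in
$f_0,\dots,f_m,g_0,\dots,g_n$, is computed by a formula of depth $O(\log(m+n))$
and size $(m+n)^{O(1)}$. For monic $f$ and $g$, the same is true with the roots
as inputs.
\end{theorem}

The formulae come from an explicit identity. Let $R$ be a ring, let $\nu\ge1$,
and let $a=\sum_{s\ge-\nu}a_sy^s$ be a Laurent series over $R$. Its Toeplitz
matrices are $T_N(a):=(a_{i-j})_{0\le i,j<N}$. Take further central
indeterminates $p,q,z$, and set
\[
E:=\nu(\nu+1),\qquad L:=\frac{E^2}{2},\qquad
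\Theta:=\prod_{l=1}^{\nu}\ \prod_{e=0}^{E-1}\Big(1-\frac{q^e}{p^l}\Big).
\]
For $h\ge0$, let $W_h(a)$ be the upper left entry of the product
\begin{equation}\label{prod}
M_1M_2\cdots M_L,\qquad
M_t:=\begin{pmatrix}1-v_t&-v_t\\ q^{-h}v_t&q^{-h}(1+v_t)\end{pmatrix},
\qquad v_t:=z\,p^t\,a(q^ty).
\end{equation}
It belongs to $R[p,q^{\pm1},z]((y))$. We write $\CT$ for the coefficient of
$p^0q^0y^0$, so that $\CT(\Theta\,W_h(a))\in R[z]$, and we define
\[
\cD_N(a):=\coeff_{z^N}\prod_{h=0}^{N-1}\CT\big(\Theta\,W_h(a)\big).
\]

\begin{theorem}\label{explicit}
\begin{enumerate}
\item[\rm(a)] If $R$ is commutative and $0\le N\le\nu$, then
$\det T_N(a)=\cD_N(a)$.
\item[\rm(b)] Let $\K$ be any field, and let $f=\prod_i(x-\alpha_i)^{m_i}$ and
$g=\prod_j(x-\beta_j)^{n_j}$ have degrees $m$ and $n$. For
$0\le d<\min\{m,n\}$, take $\nu=\max\{m,n\}$ and
\[
a=y^{d-n}\,\frac{\prod_j(1-\beta_jy)^{n_j}}{\prod_i(1-\alpha_iy)^{m_i}}.
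\]
Then $\PSres_d(f,g)=\cD_{m-d}(a)$, and
\[
\Sres_d(f,g)=(-1)^{m-d}\,\cD_{m-d}\Big(\frac{y\,a}{1-xy}\Big)\,f
+\cD_{m-d-1}\big((1-xy)\,a\big)\,g .
\]
The factors of $f$ and $g$ in this identity are $F_d$ and $G_d$.
\end{enumerate}
\end{theorem}

\noindent
For instance, when $N=\nu=1$ we have $\Theta=(1-1/p)(1-q/p)$ and
$W_0(a)=1-v_1-v_2$, so that $\CT(\Theta\,W_0(a))=1+a_0z$, as expected. As in
Poisson's formula, the multiplicities enter Theorem~\ref{explicit} only as
exponents, and no difference of roots is inverted.

\smallskip
Theorem~\ref{main} is the case $r=2$ of a statement about structured matrices.
We write $\log^*$ for the iterated logarithm.

\begin{theorem}\label{displ}
Let $A=U_1V_1+\cdots+U_rV_r$, where the $U_j$ and $V_j$ are $N\times N$
Toeplitz matrices with indeterminate entries. There is a constant $c$ such
that, if $\K$ is infinite or has at least $(2rN)^c$ elements, the
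characteristic polynomial and the adjugate of $A$ are computed by a circuit
over $\K$ of size $(2rN)^{O(1)}$ and depth
\[
O\big(\log(2rN)\,\log(2r)\big).
\]
Over smaller fields the same holds with the depth multiplied by
$2^{O(\log^*(2rN))}$.
\end{theorem}

Let $Z=(\delta_{i,j+1})$ be the lower shift matrix. The matrices $A$ for which
$A-ZAZ^{T}$ has rank at most $r$, that is, those of \emph{displacement rank} at
most $r$, have the form required in Theorem~\ref{displ}~\cite{KKM79}. In
particular Toeplitz determinants have formulae of polynomial size, and so do
Hankel determinants, by reversing the columns. For $r=N$ the theorem returns
the depth $O(\log^2N)$ known for general matrices.

The construction is uniform enough to give a bound in the bit model.

\begin{theorem}\label{space}
Given the lists of coefficients of $f,g\in\Z[x]$ in binary, all the polynomials
$\Sres_d(f,g)$, $F_d$ and $G_d$ can be computed deterministically in
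logarithmic space. For fixed $r$, the same holds for the characteristic
polynomial and the adjugate of $U_1V_1+\cdots+U_rV_r$, given integer Toeplitz
matrices $U_j,V_j$.
\end{theorem}

Finally, Theorem~\ref{main} is the missing half of an exact classification.

\begin{theorem}\label{complete}
Let $\K$ be infinite, of characteristic different from $2$. For a sequence
$(P_k)$ of polynomials over $\K$ in $k^{O(1)}$ variables, the following are
equivalent (with implied constants depending on the sequence):
\begin{enumerate}
\item[\rm(i)] $P_k$ has a formula of size $k^{O(1)}$;
\item[\rm(ii)] $P_k$ is a $\K$-linear combination of $k^{O(1)}$ principal
subresultants of the form $\PSres_{N-1}(x^{2N-1},g)$, where $N\le k^{O(1)}$ and
$g$ is monic of degree $2N-1$, with coefficients that are affine forms in the
variables of $P_k$.
\end{enumerate}
\end{theorem}

The new implication is (ii)$\Rightarrow$(i). The other one is obtained by
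combining the results of Bringmann, Ikenmeyer and Zuiddam~\cite{BIZ18} and of
Ferman~\cite{Fer26}, and we include a short proof along their lines. Thus
subresultants are complete for the class $\mathsf{VF}$ of sequences
satisfying~(i). They are not as hard as the general determinant, unless the
latter has formulae of polynomial size too.

The exponents in our size bounds are large and we have not optimized them. The
results concern formula length, parallel time and memory, and do not compete
with fast sequential algorithms. We do not know whether the factor
$2^{O(\log^*(2rN))}$ can be removed over a fixed finite field.

\medskip
Here is the idea of the proof. The quotient of $\det(I+zT_{h+1}(a))$ by
$\det(I+zT_h(a))$ is a generating function of closed walks on $\Z$ that stay in
the interval $[1,h]$ between their endpoints (Lemma~\ref{schur}). Enforcing
this constraint seems to require remembering the position of the walk, and
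hence multiplying matrices of size~$h$. We replace the test ``is $e\le0$?'' at
the $l$-th step by the geometric series $\sum_{b\ge1}(p^lq^e)^b$. The sum over
all walks then collapses to the product~\eqref{prod} of $2\times2$ matrices
(Lemma~\ref{expand}). Expanded around $p=0$, the geometric series does not
detect the sign of $e$, but expanded around $q=0$ it does. Although there are
exponentially many walks, all the relevant denominators come from one list of
polynomially many binomials. A single multiplication by their product $\Theta$
therefore passes from one expansion to the other, for all walks at once
(Lemma~\ref{sign}).

Several ingredients are classical. The link between constrained walks and
Toeplitz operators belongs to Wiener--Hopf theory, see
Spitzer~\cite{Spi56}, and the parallel between truncation and $q$-summation is
familiar from Baxter algebras~\cite{Rot69}. Re-expanding the generating
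function of a cone in another direction is the device behind the theorems of
Brion and Lawrence~\cite{Bri88,Law91}. Chistov~\cite{Chi85} computed
determinants in parallel from quotients of consecutive minors, and extracting
coefficients of a product by interpolation is Ben-Or's trick
(see~\cite{SW01}). We have not found the resulting identity,
Proposition~\ref{key}, in the literature.

We mention two applications. The first is to the Euclidean algorithm. An
integer $d<\min\{m,n\}$ is the degree of a remainder exactly when
$\PSres_d(f,g)\ne0$. In that case the monic remainder and its B\'ezout
coefficients are the quotients of $\Sres_d(f,g)$, $F_d$ and $G_d$ by
$\PSres_d(f,g)$~\cite[Ch.~6]{GG13}. Hence all of them, and with them the Pad\'e
approximants of a power series, are obtained in logarithmic depth followed by
one layer of zero tests and divisions. Over $\mathbb Q$ and over prime fields
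they are obtained in logarithmic space.

The second is to Schur polynomials, some of which are as hard as the general
determinant~\cite{CKLMSS23}. If a partition $\lambda$ has $r$ distinct part
sizes, its Jacobi--Trudi matrix consists of $r$ horizontal Toeplitz strips.
Each strip, padded with zero rows, has the form $Z^iT-Z^jT'$ with $T,T'$
Toeplitz, and the entries have formulae of logarithmic depth by interpolation.
By Theorem~\ref{displ}, over an infinite field $s_\lambda(x_1,\dots,x_k)$ has a
formula of size $(k+|\lambda|)^{O(\log 2r)}$. This is polynomial for rectangles,
and for every bounded~$r$.

\smallskip
Section~\ref{s2} establishes the identity and Theorem~\ref{explicit}.
Section~\ref{s3} turns it into circuits and algorithms, and Section~\ref{s4}
proves Theorem~\ref{complete}.

\section{Proof of Theorem~\ref{explicit}}\label{s2}

In this section the ring $R$ need not be commutative, since we shall later take
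for it a ring of matrices. We keep the notation $\nu,a,E,L,\Theta$ of the
introduction, and write $\chi(\cdot)$ for the indicator of a condition.

A \emph{walk of length} $k\ge1$ is a sequence of integers
$\mathbf i=(i_0,\dots,i_k)$ with $i_0=i_k=0$ and $i_l-i_{l-1}\ge-\nu$ for all
$l$. There are finitely many walks of each length. The \emph{weight} of
$\mathbf i$ is
\[
a_{\mathbf i}:=a_{i_k-i_{k-1}}\cdots a_{i_2-i_1}\,a_{i_1-i_0}.
\]
For $0\le h<\nu$ we set
\[
S_h:=1+\sum_{k\ge1}(-1)^{k-1}z^k\sum_{\mathbf i}a_{\mathbf i}
\prod_{l=1}^{k-1}\chi(1\le i_l\le h)\ \in R[[z]],
\]
where $\mathbf i$ runs over the walks of length $k$. We first recall the
standard meaning of these series.

\begin{lemma}\label{schur}
Let $R$ be the ring of $\rho\times\rho$ matrices over a commutative ring, and
view $T_N(a)$ as a matrix of order $\rho N$. For $0\le N\le\nu$,
\[
\det\big(I+zT_N(a)\big)=\prod_{h=0}^{N-1}\det S_h .
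\]
\end{lemma}

\begin{proof}
The blocks of $I+zT_{h+1}(a)$ with indices $1,\dots,h$ form the matrix
$I+zT_h(a)$, which is invertible over power series in $z$. Its Schur complement
is
\[
1+za_0-z^2\,(a_{-1},\dots,a_{-h})\,\big(I+zT_h(a)\big)^{-1}
\begin{pmatrix}a_1\\ \vdots\\ a_h\end{pmatrix}.
\]
Expanding the inverse as a geometric series shows that this is $S_h$. Hence
$\det(I+zT_{h+1}(a))=\det(I+zT_h(a))\det S_h$.
\end{proof}

The next lemma shows how $\Theta$ reads signs. Write
$\phi(u):=\sum_{b\ge1}u^b$. For $l\ge1$ and $e\in\Z$, we regard $\phi(p^lq^e)$
as an element of $\Z[q^{\pm1}]((p))$.

\begin{lemma}\label{sign}
Let $0\le k\le\nu$, and let $e_1,\dots,e_k$ be integers greater than $-E$. Then
\[
\CT\Big(\Theta\,\prod_{l=1}^k\phi(p^lq^{e_l})\Big)
=(-1)^k\prod_{l=1}^k\chi(e_l\le0).
\]
\end{lemma}

\begin{proof}
Let $J=\{l: e_l\le0\}$. For $l\in J$ and $u=p^lq^{e_l}$, the binomial
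$1-u^{-1}=1-q^{-e_l}/p^l$ is one of the factors of $\Theta$, because
$0\le-e_l<E$. Different values of $l$ give different factors. Since
$(1-u^{-1})\,\phi(u)=-1$, we get
\[
\Theta\,\prod_{l=1}^k\phi(p^lq^{e_l})
=(-1)^{|J|}\,\Theta'\,\prod_{l\notin J}\phi(p^lq^{e_l}),
\]
where $\Theta'$ is the product of the remaining factors of $\Theta$. Every
factor on the right lies in $\Z[q]((p))$, so the coefficient of $q^0$ is
obtained by setting $q=0$ in each of them. If some $l$ is not in $J$, then
$\phi(p^lq^{e_l})$ vanishes at $q=0$. Otherwise we are left with $(-1)^k$ times
a product of binomials of the form $1-p^{-l}$, and such a product has constant
term~$1$.
\end{proof}

We now expand the matrix product~\eqref{prod}.

\begin{lemma}\label{expand}
The coefficient of $z^0$ in $W_h(a)$ is $1$. For $k\ge1$, the coefficient of
$z^ky^0$ in $W_h(a)$ is
\[
(-1)^k\sum_{\mathbf i}a_{\mathbf i}
\sum_{\substack{b_1,\dots,b_k\ge1\\ b_1+\cdots+b_k\le L}}
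p^{kb_k}\prod_{l=1}^{k-1}\Big((p^lq^{i_l})^{b_l}-(p^lq^{i_l-h})^{b_l}\Big),
\]
where $\mathbf i$ runs over the walks of length $k$.
\end{lemma}

\begin{proof}
We have $M_t=\Lambda\,(I-v_t\,\mathbf c\,\mathbf u)$, where
\[
\Lambda=\begin{pmatrix}1&0\\0&q^{-h}\end{pmatrix},\qquad
\mathbf c=\begin{pmatrix}1\\-1\end{pmatrix},\qquad \mathbf u=(1,\ 1).
\]
Expand $M_1\cdots M_L$ according to the indices $1\le t_k<\cdots<t_1\le L$ at
which the term $-v_t\,\mathbf c\,\mathbf u$ is chosen. Put $b_k=t_k$ and
$b_l=t_l-t_{l+1}$ for $l<k$. For every $b$, the first entries of
$\Lambda^b\mathbf c$ and of $\mathbf u\Lambda^b$ are equal to $1$, and
$\mathbf u\Lambda^b\mathbf c=1-q^{-hb}$. Therefore
\[
W_h(a)=1+\sum_{k\ge1}(-1)^k\sum_{1\le t_k<\cdots<t_1\le L}
v_{t_k}\cdots v_{t_1}\prod_{l=1}^{k-1}\big(1-q^{-hb_l}\big).
\]
Choose the term $z\,a_{s_l}\,(pq^{s_l})^{t_l}y^{s_l}$ in each $v_{t_l}$, and put
$i_l=s_1+\cdots+s_l$. The choices contributing to $y^0$ correspond to the walks
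$\mathbf i$ of length $k$. As $t_l=b_l+\cdots+b_k$, we have
\[
\prod_{l=1}^k(pq^{s_l})^{t_l}=\prod_{l=1}^k(p^lq^{i_l})^{b_l}.
\]
The statement follows, since $i_k=0$ and $t_1=b_1+\cdots+b_k$.
\end{proof}

Combining the last two lemmas gives the identity on which the paper rests.

\begin{proposition}\label{key}
For any ring $R$ and $0\le h<\nu$,
\[
\CT\big(\Theta\,W_h(a)\big)\equiv S_h \pmod{z^{\nu+1}}.
\]
\end{proposition}

\begin{proof}
The coefficients of $z^0$ agree because $\CT(\Theta)=1$, which is the case
$k=0$ of Lemma~\ref{sign}. Let $1\le k\le\nu$.

The least exponent of $p$ in $\Theta$ is $-E\,(1+\cdots+\nu)=-L$. The term
indexed by $(b_1,\dots,b_k)$ in Lemma~\ref{expand} has degree
$\sum_l l\,b_l\ge\sum_lb_l$ in $p$. Hence we may drop the restriction
$\sum_lb_l\le L$ without changing the constant term of the product with
$\Theta$. The sums over the $b_l$ then separate, and the coefficient of $z^k$
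in $\CT(\Theta\,W_h(a))$ is
\[
(-1)^k\sum_{\mathbf i}a_{\mathbf i}\,
\CT\Big(\Theta\,\phi(p^k)\prod_{l=1}^{k-1}
\big(\phi(p^lq^{i_l})-\phi(p^lq^{i_l-h})\big)\Big).
\]
For every walk, $i_l\ge i_l-h\ge-\nu^2-(\nu-1)>-E$. We can thus multiply out the
product over $l$ and apply Lemma~\ref{sign} to each of its $2^{k-1}$ terms. The
constant term attached to $\mathbf i$ is
\[
(-1)^k\prod_{l=1}^{k-1}\big(\chi(i_l\le0)-\chi(i_l\le h)\big)
=-\prod_{l=1}^{k-1}\chi(1\le i_l\le h),
\]
and we obtain the coefficient of $z^k$ in $S_h$.
\end{proof}

It remains to write subresultants as Toeplitz determinants. The identities
below are known: see~\cite{Las03} for their expression through Schur functions,
and~\cite{DKSV19} for B\'ezout coefficients as principal subresultants. We
include the proof in order to fix the signs.

\begin{lemma}\label{toep}
Let $f,g$ be monic, $\bar f=y^mf(1/y)$, $\bar g=y^ng(1/y)$ and
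$a=y^{d-n}\,\bar g/\bar f$. Then $\PSres_d(f,g)=\det T_{m-d}(a)$, and
\[
F_d=(-1)^{m-d}\det T_{m-d}\Big(\frac{y\,a}{1-xy}\Big),\qquad
G_d=\det T_{m-d-1}\big((1-xy)\,a\big).
\]
\end{lemma}

\begin{proof}
The principal subresultant is the determinant of the coefficients of
$x^{m+n-d-1},\dots,x^d$ in the polynomials~\eqref{rows}. We use this as its
definition over any commutative ring and for all $0\le d\le\min\{m,n\}$, and
prove the first identity in that generality. The rows are the first $m+n-2d$
coefficients of $y^i\bar f$ for $0\le i<n-d$ and of $y^i\bar g$ for
$0\le i<m-d$. Division by $\bar f$ is a unitriangular operation on the columns.
It turns these rows into those of $y^i$ and $y^{i+n-d}a$. The resulting matrix
is block triangular, with diagonal blocks $I_{n-d}$ and the transpose of
$T_{m-d}(a)$. This proves the first identity.

Next, $G_d$ is the determinant that defines $\Sres_d(f,g)$, with the last column
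replaced by $(0,\dots,0,x^{m-d-1},\dots,x,1)$. From each of the last $m-d$ rows
except the final one, subtract $x$ times the following row. The last column
becomes $(0,\dots,0,1)$. Expanding along it gives
\[
G_d=\PSres_{d+1}\big(f(w),\,(w-x)\,g(w)\big),
\]
where the subresultant is taken with respect to a new variable $w$. The same
operations on the first $n-d$ rows give
\[
F_d=(-1)^{m-d}\,\PSres_{d+1}\big((w-x)\,f(w),\,g(w)\big).
\]
Now apply the first identity to these two pairs of polynomials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
By Lemma~\ref{schur} with $\rho=1$ and Proposition~\ref{key},
\[
\det\big(I+zT_N(a)\big)\equiv\prod_{h=0}^{N-1}\CT\big(\Theta\,W_h(a)\big)
\pmod{z^{\nu+1}}.
\]
Comparing the coefficients of $z^N$ gives (a). Part (b) follows from (a), with
$R=\K[x]$, and Lemma~\ref{toep}: the three series in that lemma have no term
below $y^{-n}$, and the three matrices have order at most $m$.
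\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{displ} and~\ref{space}}\label{s3}

We use two known facts. The first one is applied only to the small blocks.

\begin{lemma}[\cite{Ber84}]\label{berk}
Over any commutative ring, the determinant of order $\rho$ has a circuit of
size $(2\rho)^{O(1)}$ and depth $O(\log^2(2\rho))$.
\end{lemma}

\begin{lemma}[Interpolation]\label{interp}
Let $P$ be a Laurent polynomial in $j$ variables over a $\K$-algebra, with all
exponents in $[-\Delta,\Delta]$, and suppose that $|\K|>2\Delta+1$. Each
coefficient of $P$ is a $\K$-linear combination of the values of $P$ at
$(2\Delta+1)^j$ points of $(\K\setminus\{0\})^j$. The points and the linear
combination do not depend on $P$.
\end{lemma}

\begin{proposition}\label{block}
Let $a=\sum_{|s|<N}a_sy^s$, where the $a_s$ are $\rho\times\rho$ matrices with
indeterminate entries. There is a constant $c$ such that, if
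$|\K|\ge(2\rho N)^c$, the coefficients of $z^0,\dots,z^{2N}$ in
$\det(I+zT_N(a))$ are computed by a circuit of size $(2\rho N)^{O(1)}$ and depth
$O(\log(2\rho N)\log(2\rho))$.
\end{proposition}

\begin{proof}
Take $\nu=2N$, so that $L=O(N^4)$, and let $0\le h<N$. The entries of
$\Theta\,W_h(a)$ are Laurent polynomials in $p,q,y,z$. The exponents in one
factor $M_t$ are $O(\nu L)$, and those in $\Theta$ are $O(\nu E^2)$. So all
exponents in $\Theta\,W_h(a)$ are $O(\nu L^2)=O(N^9)$.

Give $p,q,y,z$ nonzero values in $\K$. Then $\Theta$ becomes a constant, and
each $M_t$ becomes a matrix of order $2\rho$ whose entries are affine forms in
fewer than $2N$ of the inputs. These forms are computed in depth
$O(\log(2N))$. Multiplying the $L$ matrices along a balanced binary tree takes
depth $O(\log L\,\log(2\rho))$.

We do this in parallel for all $h$ and for the $(2N)^{O(1)}$ points of
Lemma~\ref{interp}. In additional depth $O(\log(2N))$ we obtain the
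coefficients of $z^0,\dots,z^\nu$ in $\CT(\Theta\,W_h(a))$. By
Proposition~\ref{key}, they are the coefficients of the truncation
$\widetilde S_h$ of $S_h$ modulo $z^{\nu+1}$.

By Lemma~\ref{schur}, it remains to find the first $\nu+1$ coefficients of
$\prod_{h<N}\det\widetilde S_h$, a polynomial in $z$ of degree at most
$\rho N\nu$. We evaluate the $\widetilde S_h$ at enough values of $z$, compute
the determinants by Lemma~\ref{berk}, multiply them and interpolate. This adds
depth $O(\log(2\rho N)+\log^2(2\rho))$. Every step has size $(2\rho N)^{O(1)}$.
\end{proof}

For small fields we descend from an extension. The iteration in the next lemma
follows an idea of Jung~\cite{Jun85}.

\begin{lemma}\label{descent}
Let $\K$ be finite, and let $\K_e$ be its extension of degree $e\ge2$.
Polynomials with coefficients in $\K$ that are computed by a circuit over
$\K_e$ of size $S$ and depth $\delta$ are also computed by a circuit over $\K$
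of size $S\,e^{O(1)}$ and depth $(\delta+\log e)\,2^{O(\log^*e)}$.
\end{lemma}

\begin{proof}
Write $\K_e=\K[w]/(\mu)$, and represent the value of each node by its $e$
coordinates in the basis $1,w,\dots,w^{e-1}$. These are polynomials over $\K$ in
the inputs, and each output is its own first coordinate. For $e\le6$ we compute
with the coordinates directly, losing a constant factor.

Let $e\ge7$ and $e'=\lceil2\log_2e\rceil<e$, so that $|\K_{e'}|\ge e^2$. Cut
the circuit into slices of depth $\lfloor\log_2e\rfloor$. Each node of a slice
is given by a formula with at most $e$ leaves, and these leaves are inputs,
constants or nodes of earlier slices. Regard them as polynomials in $w$ of
degree less than $e$. Before reduction modulo $\mu$, the formula then computes
a polynomial in $w$ of degree less than $e^2$. The coordinates of the node are
therefore fixed $\K_{e'}$-linear combinations of the values of this formula at
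$e^2$ distinct points $w\in\K_{e'}$.

Each slice costs depth $O(\log e)$ in this way. We obtain a circuit over
$\K_{e'}$ of size $O(Se^4)$ and depth $O(\delta+\log e)$. After $O(\log^*e)$
repetitions the degree of the extension is at most $6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{displ}]
Assume first that $\K$ is large. The matrix
\[
B=\begin{pmatrix}0&-U_1&\cdots&-U_r\\ V_1&0&\cdots&0\\
\vdots&\vdots&&\vdots\\ V_r&0&\cdots&0\end{pmatrix}
\]
satisfies $\det(I+zB)=\det(I+z^2A)$, as one sees by taking a Schur complement.
All its blocks are Toeplitz. After a simultaneous permutation of rows and
columns it therefore becomes $T_N(a)$, where $a=\sum_{|s|<N}a_sy^s$ has
coefficients of order $\rho=r+1$. Since $\det(I+z^2A)$ has degree at most $2N$,
Proposition~\ref{block} gives all its coefficients, and hence the
characteristic polynomial of $A$.

For $0\le i,j<N$, let $E_{ij}$ be the matrix unit in position $(i,j)$. The
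cofactor of $A$ in this position is $\det(A+E_{ij})-\det A$, and
\[
E_{ij}=Z^i(Z^T)^j-Z^{i+1}(Z^T)^{j+1}
\]
is a sum of two products of Toeplitz matrices. So the adjugate is obtained from
the previous case with $r+2$ in place of $r$.

If $\K$ is too small, we build the circuit over an extension of degree
$O(\log(2rN))$ and apply Lemma~\ref{descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $N=m+n-2d$, and let $A$ be the matrix of the coefficients of
$x^{m+n-d-1},\dots,x^d$ in the polynomials~\eqref{rows}. With the convention
that coefficients with indices out of range are zero,
\[
A=(Z^T)^{m-d}\,\big(f_{d+i-j}\big)_{0\le i,j<N}
+Z^{n-d}\,\big(g_{n+i-j}\big)_{0\le i,j<N}.
\]
Indeed, the first summand supplies the first $n-d$ rows, and the second one
supplies the last $m-d$ rows. The matrix $A$ differs from the matrix defining
$\Sres_d(f,g)$ only in the last column. Hence the coefficients of $F_d$ and
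$G_d$ are the cofactors of the last column of $A$.

By Theorem~\ref{displ} with $r=2$, these cofactors have circuits of depth
$O(\log(m+n))$. The same then holds for the coefficients of
$\Sres_d(f,g)=F_df+G_dg$. Unfolding the circuits gives formulae of the same
depth and of size $(m+n)^{O(1)}$. Finally, if $f$ and $g$ are monic, their
coefficients are obtained from the roots in depth $O(\log(m+n))$, by applying
Lemma~\ref{interp} to the products of linear factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{space}]
The reductions in the last two proofs can be carried out in logarithmic space,
and a composition of two such computations is again one. So it suffices to
compute the coefficients in Proposition~\ref{block} for fixed $\rho$ and
integer inputs. Let $\lambda\ge N$ be the length of the input. The outputs have
absolute value less than $2^\beta$ for some $\beta=\lambda^{O(1)}$. Let
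$\Delta=\lambda^{O(1)}$ bound all the exponents met in the proof of that
proposition.

Let $\pi$ be a prime with $2\Delta+1<\pi\le\lambda^{O(1)}$. For a Laurent
polynomial $P$ over $\F_\pi$ with exponents in $[-\Delta,\Delta]$, and for
$|k|\le\Delta$, we have
\[
\coeff_{w^k}P=-\sum_{w\in\F_\pi\setminus\{0\}}w^{-k}P(w).
\]
We use this identity, one variable at a time, in place of Lemma~\ref{interp}.
The computation in Proposition~\ref{block} then becomes a bounded number of
nested sums and ordered products. Each has $\lambda^{O(1)}$ terms, which are
elements of $\F_\pi$ or matrices of bounded order over $\F_\pi$. Evaluating them
by nested loops requires a bounded number of counters and residues, hence space
$O(\log\lambda)$.

By Chebyshev's estimates, the product of these primes $\pi$ exceeds
$2^{\beta+1}$ if the exponent in the upper bound for $\pi$ is large enough. Add
$2^\beta$ to each output to make it positive. Its binary expansion can be
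recovered from its residues modulo these primes in logarithmic
space~\cite{CDL01,HAB02}, and we then subtract $2^\beta$.
\end{proof}

\section{Proof of Theorem~\ref{complete}}\label{s4}

For a ring element $b$, put
$Q(b):=\left(\begin{smallmatrix}b&1\\1&0\end{smallmatrix}\right)$. The
\emph{continuant} $K(b_1,\dots,b_N)$ is the upper left entry of
$Q(b_1)\cdots Q(b_N)$. The first lemma is a variant of the construction
in~\cite[Section~3]{BIZ18}.

\begin{lemma}\label{biz}
Suppose that $\K$ does not have characteristic $2$, and that $P$ has a formula
of depth at most $\delta$. There are $N\le2\cdot14^\delta+1$, affine forms
$\ell_1,\dots,\ell_N$ and integers $1\le w_i\le3^\delta$ such that $P$ is the
coefficient of $\varepsilon^{3^\delta}$ in
$K(\varepsilon^{w_1}\ell_1,\dots,\varepsilon^{w_N}\ell_N)$.
\end{lemma}

\begin{proof}
Let $\mathbf e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and
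$\mathbf e'=\mathbf e^T$. Call \emph{letters} the matrices $I+b\,\mathbf e$ and
$I+b\,\mathbf e'$, where $b=\varepsilon^w\ell$ with $\ell$ affine and
$1\le w\le3^\delta$. The inverse of a letter is a letter. We show by induction
on $\delta$ that some product of at most $14^\delta$ letters is congruent to
$I+\varepsilon^{3^\delta}P\,\mathbf e$ modulo $\varepsilon^{3^\delta+1}$.
Conjugating by $Q(0)$ then gives the same statement for $\mathbf e'$.

If the formula is a leaf, one letter suffices. Otherwise write $P=P_1P_2$,
where either $P_1$ and $P_2$ are the two subformulae, or $P_1$ is their sum and
$P_2=1$. Put $w=3^{\delta-1}$. By induction there are products $X$ and $Y$, of
at most $2\cdot14^{\delta-1}$ and $14^{\delta-1}$ letters, with
\[
X\equiv I+\varepsilon^wP_1\,\mathbf e,\qquad
Y\equiv I+\varepsilon^wP_2\,\mathbf e'\pmod{\varepsilon^{w+1}}.
\]
The commutator $(X,Y):=XYX^{-1}Y^{-1}$ equals $I+(XY-YX)X^{-1}Y^{-1}$. It is
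thus congruent to $I+\varepsilon^{2w}P\,[\mathbf e,\mathbf e']$ modulo
$\varepsilon^{2w+1}$. As $[[\mathbf e,\mathbf e'],\mathbf e]=2\mathbf e$, the
same computation gives
\[
\big((X,Y),\,I+\tfrac12\varepsilon^w\mathbf e\big)\equiv
I+\varepsilon^{3w}P\,\mathbf e\pmod{\varepsilon^{3w+1}}.
\]
This product has at most $12\cdot14^{\delta-1}+2\le14^\delta$ letters, which
completes the induction.

To conclude, note that $I+b\,\mathbf e=Q(b)Q(0)$ and
$I+b\,\mathbf e'=Q(0)Q(b)$. A final multiplication by $Q(0)$ on the right moves
the upper right entry to the upper left position.
\end{proof}

The second lemma is a version of the degeneration
in~\cite[Theorem~4.1]{Fer26}.

\begin{lemma}\label{fer}
Let $g=x^{2N-1}+\sum_{s=0}^{2N-2}\eta_{s+2}\,x^s$, where
\[
\eta_{2i}=(-1)^{i-1}b_i\,\zeta^{-2i^2},\qquad
\eta_{2i+1}=\zeta^{-i^2-(i+1)^2}.
\]
Then $K(b_1,\dots,b_N)$ is the coefficient of $\zeta^{-2(1^2+\cdots+N^2)}$ in
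$\PSres_{N-1}(x^{2N-1},g)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{toep} and a reversal of the columns, the subresultant equals
$(-1)^{\binom N2}\det(\eta_{i+j})_{1\le i,j\le N}$. Multiply row $i$ by
$\zeta^{i^2}$ and column $j$ by $\zeta^{j^2}$. The exponent of $\zeta$ in
position $(i,j)$ becomes $\lfloor(i-j)^2/2\rfloor$. Setting $\zeta=0$ therefore
leaves the tridiagonal matrix with diagonal entries $(-1)^{i-1}b_i$ and
off-diagonal entries $1$. By the three-term recurrence, its determinant is
$(-1)^{\binom N2}K(b_1,\dots,b_N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{complete}]
If (ii) holds, we substitute the affine forms into the formulae of
Theorem~\ref{main} and take the linear combination. This gives (i).

If (i) holds, then $P_k$ has a formula of depth $O(\log k)$ by~\cite{Bre74}. By
Lemmas~\ref{biz} and~\ref{fer}, $P_k$ is a coefficient, with respect to
$\varepsilon$ and $\zeta$, of some $\PSres_{N-1}(x^{2N-1},g)$. Here $N$ and all
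the exponents of $\varepsilon$ and $\zeta$ are $k^{O(1)}$ in absolute value.
When $\varepsilon$ and $\zeta$ receive nonzero values in $\K$, the coefficients
of $g$ become affine forms in the variables of $P_k$. Lemma~\ref{interp} now
gives (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW24} R.~Andrews, A.~Wigderson. Constant-depth arithmetic circuits for
linear algebra problems. \emph{Proc. FOCS 2024}; arXiv:2404.10839.

\bibitem{Ber84} S.~J.~Berkowitz. On computing the determinant in small parallel
time using a small number of processors. \emph{Inform. Process. Lett.} 18
(1984), 147--150.

\bibitem{BGH82} A.~Borodin, J.~von zur Gathen, J.~Hopcroft. Fast parallel
matrix and GCD computations. \emph{Inform. and Control} 52 (1982), 241--256.

\bibitem{BDKSV17} A.~Bostan, C.~D'Andrea, T.~Krick, A.~Szanto, M.~Valdettaro.
Subresultants in multiple roots: an extremal case. \emph{Linear Algebra Appl.}
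529 (2017), 185--198.

\bibitem{BKSV20} A.~Bostan, T.~Krick, A.~Szanto, M.~Valdettaro. Subresultants
of $(x-\alpha)^m$ and $(x-\beta)^n$, Jacobi polynomials and complexity.
\emph{J. Symbolic Comput.} 101 (2020), 330--351.

\bibitem{Bre74} R.~P.~Brent. The parallel evaluation of general arithmetic
expressions. \emph{J. ACM} 21 (1974), 201--206.

\bibitem{BIZ18} K.~Bringmann, C.~Ikenmeyer, J.~Zuiddam. On algebraic branching
programs of small width. \emph{J. ACM} 65 (2018), Art.~32.

\bibitem{Bri88} M.~Brion. Points entiers dans les poly\`edres convexes.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 21 (1988), 653--663.

\bibitem{CKLMSS23} P.~Chaugule, M.~Kumar, N.~Limaye, C.~K.~Mohapatra, A.~She,
S.~Srinivasan. Schur polynomials do not have small formulas if the determinant
does not. \emph{Comput. Complexity} 32 (2023); arXiv:1911.12520.

\bibitem{Chi85} A.~L.~Chistov. Fast parallel calculation of the rank of
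matrices over a field of arbitrary characteristic. \emph{Proc. FCT 1985},
Lecture Notes in Comput. Sci. 199, 63--69.

\bibitem{CDL01} A.~Chiu, G.~Davida, B.~Litow. Division in logspace-uniform
$\mathrm{NC}^1$. \emph{Theor. Inform. Appl.} 35 (2001), 259--275.

\bibitem{DKS13} C.~D'Andrea, T.~Krick, A.~Szanto. Subresultants in multiple
roots. \emph{Linear Algebra Appl.} 438 (2013), 1969--1989.

\bibitem{DKSV19} C.~D'Andrea, T.~Krick, A.~Szanto, M.~Valdettaro. Closed
formula for univariate subresultants in multiple roots. \emph{Linear Algebra
Appl.} 565 (2019), 123--155.

\bibitem{Fer26} A.~Ferman. The complete extended Euclidean scheme is not in
piecewise arithmetic $\mathrm{AC}^0$. arXiv:2608.01987, 2026.

\bibitem{Gat84} J.~von zur Gathen. Parallel algorithms for algebraic problems.
\emph{SIAM J. Comput.} 13 (1984), 802--824.

\bibitem{GG13} J.~von zur Gathen, J.~Gerhard. \emph{Modern Computer Algebra},
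third edition. Cambridge University Press, 2013.

\bibitem{HAB02} W.~Hesse, E.~Allender, D.~A.~M.~Barrington. Uniform
constant-depth threshold circuits for division and iterated multiplication.
\emph{J. Comput. System Sci.} 65 (2002), 695--716.

\bibitem{Jun85} H.~Jung. Depth efficient transformations of arithmetic into
Boolean circuits. \emph{Proc. FCT 1985}, Lecture Notes in Comput. Sci. 199,
167--174.

\bibitem{KKM79} T.~Kailath, S.-Y.~Kung, M.~Morf. Displacement ranks of matrices
and linear equations. \emph{J. Math. Anal. Appl.} 68 (1979), 395--407.

\bibitem{Las03} A.~Lascoux. \emph{Symmetric Functions and Combinatorial
Operators on Polynomials}. CBMS Regional Conf. Ser. in Math. 99, Amer. Math.
Soc., 2003.

\bibitem{Law91} J.~Lawrence. Rational-function-valued valuations on polyhedra.
In \emph{Discrete and Computational Geometry}, DIMACS Ser. 6, Amer. Math. Soc.,
1991, 199--208.

\bibitem{Rot69} G.-C.~Rota. Baxter algebras and combinatorial identities I, II.
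\emph{Bull. Amer. Math. Soc.} 75 (1969), 325--334.

\bibitem{RS20} M.-F.~Roy, A.~Szpirglas. Sylvester double sums, subresultants
and symmetric multivariate Hermite interpolation. \emph{J. Symbolic Comput.} 96
(2020), 85--107.

\bibitem{SW01} A.~Shpilka, A.~Wigderson. Depth-3 arithmetic circuits over
fields of characteristic zero. \emph{Comput. Complexity} 10 (2001), 1--27.

\bibitem{Spi56} F.~Spitzer. A combinatorial lemma and its application to
probability theory. \emph{Trans. Amer. Math. Soc.} 82 (1956), 323--339.

\bibitem{Syl53} J.~J.~Sylvester. On a theory of the syzygetic relations of two
rational integral functions. \emph{Philos. Trans. Roy. Soc. London} 143 (1853),
407--548.

\end{thebibliography}

\end{document}
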